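\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{maintheo}[theo]{Main Theorem}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{ques}[theo]{Question}
\numberwithin{equation}{section}

\newcommand{\Pom}{\mathcal{P}(\omega)/\mathrm{fin}}
\newcommand{\val}[1]{\llbracket #1\rrbracket}
\newcommand{\A}{\mathbb{A}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cf}{\operatorname{cf}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\sss}{\mathfrak{s}}
\newcommand{\cc}{\mathfrak{c}}

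\begin{document}

\title{On lengths of towers which generate ultrafilters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{03E35, 03E17, 03E05}
\keywords{cardinal characteristics; towers; simple P-points; ultrafilter number; splitting number; large continuum}

\begin{abstract}
Starting from a Mahlo cardinal, we construct a model in which one ultrafilter on $\omega$ is generated by a tower of length $\omega_1$ and another by a tower of length $\lambda$, where $\lambda>\omega_1$ is any prescribed regular cardinal. The continuum can be $\lambda$ or larger. In particular, $\uu<\sss$ is consistent with an arbitrarily large gap. The forcing is a two-dimensional system of Boolean algebras which diagonalizes ultrafilters in both directions.
\end{abstract}

\maketitle

\section{Introduction}

A recurring question about $\Pom$ is whether maximal descending configurations of different lengths can exist side by side. Fischer, Koelbing, and Wohofsky~\cite{FKW} studied it for \emph{distributivity matrices}, that is, refining sequences of mad families which have no common refinement. The least height of such a matrix is $\hh$ (see~\cite{BPS}). They forced $\hh=\omega_1$ together with a matrix of any prescribed regular height $\lambda>\omega_1$ whose maximal branches are towers of length $\lambda$. Brendle~\cite{BrBase} then obtained in ZFC matrices of every regular height between $\sss$ and $\cc$, without control over the branches.

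Here we ask for the most that a branch can do, namely to decide every subset of $\omega$.

\begin{defi}
Let $\theta$ be regular and uncountable. A $\subseteq^*$-decreasing sequence $\langle a_\xi\mid\xi<\theta\rangle$ of infinite subsets of $\omega$ \emph{generates an ultrafilter} if for every $x\subseteq\omega$ there is $\xi<\theta$ with $a_\xi\subseteq^* x$ or $a_\xi\subseteq^*\omega\setminus x$. The ultrafilter $\{x\mid\exists\xi\ a_\xi\subseteq^*x\}$ is then called a \emph{simple $P_\theta$-point}.
\end{defi}

For such towers, different lengths are much harder to combine. Nyikos showed that $\theta$ has to be $\bb$ or $\dd$, and asked whether two different values can occur (see~\cite{BS87,BM}). If they do, then $\uu<\sss$. Blass and Shelah~\cite{BS87} proved the consistency of $\uu=\omega_1<\sss=\omega_2$. Their argument for two simple $P$-points turned out to have a gap, and Nyikos's question was settled only by Br\"auninger and Mildenberger~\cite{BM}. Using a forcing of Guzm\'an and Kalajdzievski~\cite{GK}, they produced a simple $P_{\omega_1}$-point together with a simple $P_{\omega_2}$-point.

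As far as we know, all previous models of $\uu<\sss$, and even of $\rr<\sss$, come from countable support iterations and satisfy $\cc=\omega_2$. Finite support iterations add Cohen reals at limit stages, and these destroy every ultrafilter of an earlier stage (see~\cite{BrProblems} for a survey of open problems about large continuum). Matrix iterations do yield $\uu<\dd$ (see~\cite{BS89}) and $\bb<\sss$ (see~\cite{BF}) with arbitrary gaps, but they diagonalize ultrafilters in only one of their two directions. We show how to do it in both.

\begin{maintheo}\label{main}
Let $V_0$ be a model of ZFC and GCH. In $V_0$, let $\kappa$ be a Mahlo cardinal and let $\kappa<\lambda\le\mu$ be cardinals with $\lambda$ regular and $\cf(\mu)\ge\kappa$. Then there is a $\kappa$-c.c.\ extension of $V_0$ in which $\kappa=\omega_1$, there are a simple $P_{\omega_1}$-point and a simple $P_\lambda$-point, and
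\[
\omega_1=\hh=\bb=\rr=\uu\;<\;\sss=\dd=\lambda\;\le\;\cc=\mu .
\]
\end{maintheo}

For example, $\lambda=\mu=\kappa^{++}$ gives $\uu=\omega_1$ and $\sss=\cc=\omega_3$. We do not know whether the Mahlo cardinal is needed, and our method does not make the shorter tower longer than $\omega_1$.

The construction begins with two finite support iterations of Mathias forcings with respect to ultrafilters. One adds a tower $\langle r_\xi\mid\xi<\kappa\rangle$, and the other adds a tower $\langle m_\beta\mid\beta<\lambda\rangle$. Of each iteration we retain only a family of Boolean retractions from later stages to earlier ones. Informally, a retraction evaluates every statement under the assumption that the generic real pauses after a given finite stem. We call the resulting structure a \emph{line} (see Section~\ref{sec:lines}).

In Section~\ref{sec:grid}, we complete the two lines to a \emph{grid} of complete Boolean algebras $\B_{\xi,\beta}$ all of whose rows and columns are lines. No real added by $\B_{\xi,\beta}$ splits $r_\xi$ or $m_\beta$. Thus $r_\xi$ has to obey promises which depend on $m_\beta$, and conversely. This circularity is resolved by letting the two reals take turns: one pauses while the other is extended. The key step is Lemma~\ref{lem:switch}, which says that the turn can always be handed over.

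In Section~\ref{sec:cc}, we show that the union of the grid has the $\kappa$-c.c., so that every real appears at some vertex. We make no attempt to preserve the cardinals below $\kappa$. The Mahlo property is used only for columns of cofinality $\kappa$. Section~\ref{sec:disc} contains consequences for distributivity matrices and near coherence, and two questions.

Several ingredients have predecessors. Extending the ultrafilters of a Mathias iteration along a second direction goes back to Blass and Shelah~\cite{BS89}; see also~\cite{Sh04}. At a vertex both of whose coordinates are limits, our algebra is a version of Brendle's amalgamated limit~\cite{BrShattered}. Lemma~\ref{lem:pull} is in the spirit of the ultrafilter limits of~\cite{GMS}. That a $\sigma$-centered forcing can add an unbounded real and yet preserve a $P$-point is known from Eisworth's work~\cite{Eis}.

\section{Preliminaries}\label{sec:prelim}

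\subsection{Cardinal characteristics}
Ultrafilters on $\omega$ are always nonprincipal. We follow~\cite{Blass} for the distributivity, bounding, dominating, reaping, ultrafilter, and splitting numbers, and we use the ZFC inequalities
\[
\omega_1\le\hh\le\bb\le\rr\le\uu\qquad\text{and}\qquad\sss\le\dd\le\cc .
\]
The following fact is known. We include a proof because it yields the values in the Main Theorem.

\begin{lemm}\label{lem:two}
Let $\theta<\lambda$ be regular and uncountable. Suppose that $\langle a_\xi\mid\xi<\theta\rangle$ and $\langle b_\beta\mid\beta<\lambda\rangle$ both generate ultrafilters.
\begin{enumerate}
\item For every finite-to-one $f\colon\omega\to\omega$ there are $\xi,\beta$ such that $f[a_\xi]\cap f[b_\beta]$ is finite.
\item $\sss=\dd=\lambda$.
\end{enumerate}
\end{lemm}

\begin{proof}
(1) Otherwise each set $f^{-1}[f[a_\xi]]$ belongs to the second ultrafilter. As $\theta<\lambda$, there is a single $\beta$ with $f[b_\beta]\subseteq^*f[a_\xi]$ for all $\xi$. Split $f[b_\beta]$ into two infinite sets. Some $a_\xi$ is almost disjoint from the preimage of one of them, a contradiction.

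(2) Given fewer than $\lambda$ sets, some $b_\beta$ is split by none of them. So $\lambda\le\sss\le\dd$. Now let $g\in\omega^\omega$ be increasing, and choose $0=n_0<n_1<\cdots$ with $g(n_k)<n_{k+1}$. Take finite-to-one maps $f_0,f_1$ such that each interval $[n_k,n_{k+2})$ is a fiber of one of them, and take $\xi,\beta$ satisfying (1) for both. For all large $k$, the interval $[n_k,n_{k+2})$ misses $a_\xi$ or $b_\beta$. For such $k$ and $n\in[n_k,n_{k+1})$ we get
\[
\max\{\min(a_\xi\setminus n),\min(b_\beta\setminus n)\}\ge n_{k+2}>g(n).
\]
Hence the $\lambda$ many functions on the left form a dominating family.
\end{proof}

\subsection{Boolean algebras}
We write $\A\lessdot\B$ if $\A$ is a complete subalgebra of the complete Boolean algebra $\B$. In this case the \emph{projection} of $b\in\B$ to $\A$ is the least element of $\A$ above $b$. Every nonzero element of $\A$ below the projection is compatible with $b$. A \emph{retraction} is a Boolean homomorphism $\pi\colon\B\to\A$ which is the identity on $\A$. Retractions are \emph{not} required to preserve infinite meets.

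A \emph{$\B$-real} is a function $u\colon\omega\to\B$, regarded as a name for the set $u^G=\{k\mid u(k)\in G\}$. Every subset of $\omega$ in a $\B$-generic extension has such a name. Set operations on $\B$-reals are performed pointwise, and subsets of $\omega$ in the ground model are identified with $\{0,1\}$-valued $\B$-reals. The Boolean value
\[
\val{u\subseteq v}=\bigwedge_{k<\omega}\bigl(\neg u(k)\vee v(k)\bigr)
\]
is preserved by complete embeddings. For a homomorphism $\pi$ we write $\pi u$ for $\pi\circ u$. If $s\subseteq\omega$ is finite, then $\pi\val{s\subseteq u}=\val{s\subseteq\pi u}$, because only a finite meet is involved.

All our retractions come from the next lemma.

\begin{lemm}\label{lem:hom}
Let $\A$ be a complete Boolean algebra, $\B$ a Boolean algebra, and $S$ a meet-semilattice. Let $P\colon S\to\A$ and $e\colon S\to\B$ preserve binary meets, and suppose that $P(p)\ne0$ implies $e(p)\neq0$. Then there is a homomorphism $\pi\colon\B\to\A$ with $\pi(e(p))\ge P(p)$ for all $p\in S$.
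\end{lemm}

\begin{proof}
If $G$ is generic for $\A$, then $\{e(p)\mid P(p)\in G\}$ is closed under binary meets and does not contain $0$. Let $\dot H$ be an $\A$-name for an ultrafilter on $\check\B$ containing this set, and put $\pi(b)=\val{\check b\in\dot H}$.
\end{proof}

Note that if two homomorphisms on the same algebra satisfy $\pi(b)\ge\pi'(b)$ for all $b$, then they are equal, as one sees by taking complements.

\section{Lines of Boolean algebras}\label{sec:lines}

In this section, we define lines, check that Mathias iterations give rise to lines, and show how to pull ultrafilters back along a line.

\subsection{Definition and basic properties}

\begin{defi}
An \emph{axis} $I$ of length $\theta$ consists of pairwise disjoint nonempty sets $I_\alpha$ for $0<\alpha<\theta$, together with a \emph{level} $\ell(i)<\alpha$ and a finite \emph{stem} $s_i\subseteq\omega$ for each $i\in I_\alpha$. If $\alpha$ is a successor, we require $\ell(i)=\alpha-1$ for all $i\in I_\alpha$. If $\alpha$ is a limit, we require that the levels are cofinal in $\alpha$ and that the stems are empty.
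\end{defi}

We say that a property holds for \emph{cofinally many} $i\in I_\alpha$ if for every $\alpha_0<\alpha$ it holds for some $i\in I_\alpha$ with $\ell(i)\ge\alpha_0$. For successor $\alpha$, this just means that it holds for some $i\in I_\alpha$.

\begin{defi}\label{def:line}
A \emph{line} over $I$ of length $\theta'\le\theta$ consists of
\begin{itemize}
\item a $\lessdot$-increasing sequence $\langle\B_\alpha\mid\alpha<\theta'\rangle$ of complete Boolean algebras,
\item retractions $\pi_i\colon\B_\alpha\to\B_{\ell(i)}$ for $0<\alpha<\theta'$ and $i\in I_\alpha$,
\item for $\alpha+1<\theta'$, a $\B_\alpha$-name $\U_\alpha$ for an ultrafilter on $\omega$ and a $\B_{\alpha+1}$-real $r_\alpha$,
\end{itemize}
such that the following hold:
\begin{enumerate}
\item[(L1)] If $\alpha>0$ and $0\ne b\in\B_\alpha$, then $\pi_i(b)\neq0$ for cofinally many $i\in I_\alpha$.
\item[(L2)] If $i\in I_{\alpha+1}$ and $u$ is a $\B_\alpha$-real, then
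\[
\pi_i\val{r_\alpha\subseteq u}=\val{s_i\subseteq u}\wedge\val{u\in\U_\alpha}.
\]
\end{enumerate}
\end{defi}

Thus $\pi_i$ treats $r_\alpha$ as if it consisted of $s_i$ followed by points at infinity which lie in exactly the sets from $\U_\alpha$. No relation between different retractions is required, and limit stages need not be direct limits.

A \emph{descent} from $\alpha$ to $\alpha_0<\alpha$ is a finite sequence $\langle i_1,\dots,i_n\rangle$ with $i_1\in I_\alpha$, $i_{k+1}\in I_{\ell(i_k)}$, and $\ell(i_n)=\alpha_0$. We identify it with the retraction $\pi_{i_n}\circ\dots\circ\pi_{i_1}\colon\B_\alpha\to\B_{\alpha_0}$. The identity counts as a descent from $\alpha$ to $\alpha$.

\begin{lemm}\label{lem:basic}
In every line, the following hold.
\begin{enumerate}
\item For $i\in I_{\alpha+1}$, we have $\pi_i(r_\alpha(k))=1$ if $k\in s_i$, and $\pi_i(r_\alpha(k))=0$ otherwise.
\item $r_\alpha$ is forced to be infinite and almost contained in every member of $\U_\alpha$.
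\item If $\alpha_0\le\alpha$ and $0\ne b\in\B_\alpha$, then $\sigma(b)\ne0$ for some descent $\sigma$ from $\alpha$ to $\alpha_0$.
\end{enumerate}
\end{lemm}

\begin{proof}
For (1), apply (L2) to $u=\omega\setminus\{k\}$.

For (2), note first that $\pi_i\val{r_\alpha\subseteq n}=0$ for all $i\in I_{\alpha+1}$ and $n<\omega$. So $\val{r_\alpha\subseteq n}=0$ by (L1). Now let $u$ be a $\B_\alpha$-real, and let $b\in\B_{\alpha+1}$ satisfy $0\neq b\le\val{u\in\U_\alpha}$. Choose $i$ with $\pi_i(b)\ne0$. Then $\pi_i(b)\le\val{u\in\U_\alpha}$, and therefore
\[
\pi_i\bigl(b\wedge\val{r_\alpha\subseteq u\cup s_i}\bigr)=\pi_i(b)\ne0.
\]
So the elements forcing $r_\alpha\subseteq^*u$ are dense below $\val{u\in\U_\alpha}$.

Item (3) follows from (L1) by induction on $\alpha$.
\end{proof}

To verify (L2), we will use the following criterion.

\begin{lemm}\label{lem:crit}
Let $\A\lessdot\B$, let $\pi\colon\B\to\A$ be a retraction, $\U$ an $\A$-name for an ultrafilter, $r$ a $\B$-real, and $s\subseteq\omega$ finite. Suppose that
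\begin{enumerate}
\item[(a)] $\pi\val{s\subseteq r}=1$ and $\pi\val{r\subseteq s}=0$, and
\item[(b)] $\pi\val{r\subseteq u}\ge\val{s\subseteq u}$ for every $\A$-real $u$ with $\val{u\in\U}=1$.
\end{enumerate}
Then $\pi\val{r\subseteq w}=\val{s\subseteq w}\wedge\val{w\in\U}$ for every $\A$-real $w$.
\end{lemm}

\begin{proof}
Let $a=\val{w\in\U}$ and $u(k)=w(k)\vee\neg a$. Then $\val{u\in\U}=1$ and $\val{r\subseteq w}\ge a\wedge\val{r\subseteq u}$. So (b) gives the inequality $\ge$.

For the converse, $\val{s\subseteq r}\wedge\val{r\subseteq w}\le\val{s\subseteq w}$ yields $\pi\val{r\subseteq w}\le\val{s\subseteq w}$. Let $w'=(\omega\setminus w)\cup s$. By the first paragraph, $\pi\val{r\subseteq w'}\ge\neg a$. Since $\val{r\subseteq w}\wedge\val{r\subseteq w'}\le\val{r\subseteq s}$, it follows from (a) that $\pi\val{r\subseteq w}\le a$.
\end{proof}

\subsection{Mathias iterations are lines}
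For an ultrafilter $\U$, the conditions of Mathias forcing $\M(\U)$ are the pairs $(s,A)$ where $s\subseteq\omega$ is finite and $A\in\U$ lies above $s$. We have $(t,B)\le(s,A)$ if $s\subseteq t\subseteq s\cup A$ and $B\subseteq A$. The generic real $r$ is infinite, and $(s,A)$ forces $s\subseteq r\subseteq s\cup A$.

\begin{lemm}\label{lem:mathias}
Let $\langle C_\alpha\mid\alpha<\theta\rangle$ be a sequence of posets. There are an axis $I$ and a line over $I$, both of length $\theta$, such that:
\begin{enumerate}
\item $\B_\alpha$ is the completion of stage $\alpha$ of the finite support iteration with iterands $\M(\U_\alpha)\times\check C_\alpha$; in particular $\B_0=\{0,1\}$.
\item The reals $r_\alpha$ are forced to be $\subseteq^*$-decreasing.
\item $|I_{\alpha+1}|=|C_\alpha|+\aleph_0$, and $|I_\alpha|=\cf(\alpha)$ for limit $\alpha$.
\end{enumerate}
\end{lemm}

\begin{proof}
Define the iteration recursively. Let $\U_\alpha$ name an ultrafilter containing all earlier Mathias reals, and let $r_\alpha$ be the Mathias real added by $\M(\U_\alpha)$. This gives (1) and (2).

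For limit $\alpha$, let $I_\alpha$ be a copy of a cofinal subset of $\alpha$ of size $\cf(\alpha)$, with the obvious levels. Let $\pi_i$ be any retraction onto $\B_{\ell(i)}$; one exists by Lemma~\ref{lem:hom} with $S=\B_{\ell(i)}$. Then (L1) holds because the union of the earlier algebras is dense in $\B_\alpha$.

Let $I_{\alpha+1}$ be a copy of $[\omega]^{<\omega}\times C_\alpha$, where $i=(s,c)$ has stem $s$. Fix such an $i$. Let $S$ consist of the pairs $(b,A)$ such that $b\in\B_\alpha$ and $A$ is a $\B_\alpha$-real which is forced to be in $\U_\alpha$ and to lie above $s$. Put $P(b,A)=b$. Let $e_i(b,A)\in\B_{\alpha+1}$ be given by the condition $(b,((s,A),c))$, and let it be $0$ if $b=0$. Lemma~\ref{lem:hom} yields a homomorphism $\pi_i$ with $\pi_i(e_i(b,A))\ge b$. As $e_i(b,A)\le b$, it is a retraction.

The nonzero elements $e_i(b,A)$, for varying $i$, are dense in $\B_{\alpha+1}$, so (L1) holds. For (L2) we use Lemma~\ref{lem:crit}. We have $e_i(1,A)\le\val{s\subseteq r_\alpha}$ and $\val{r_\alpha\subseteq s}=0$, which gives (a). If $u$ is forced to be in $\U_\alpha$ and $A$ is the part of $u$ above $s$, then $e_i(\val{s\subseteq u},A)\le\val{r_\alpha\subseteq u}$, which gives (b).
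\end{proof}

\subsection{Pulling back ultrafilters}
In the next lemma, the names $\F_{\alpha'}$ are unrelated to the ultrafilters of the line. In the application they will come from the other direction of the grid.

\begin{lemm}\label{lem:pull}
Let $\B_\alpha$, where $\alpha>0$, be a stage of a line. For each $\alpha'<\alpha$, let $\F_{\alpha'}$ be a $\B_{\alpha'}$-name for an ultrafilter on $\omega$. Then there is a $\B_\alpha$-name $\F$ for an ultrafilter on $\omega$ with the following property. If $0\neq b\in\B_\alpha$ and $u$ is a $\B_\alpha$-real with $\val{u\in\F}=1$, then
\[
\pi_i(b)\wedge\val{\pi_iu\in\F_{\ell(i)}}\ne0\quad\text{for cofinally many }i\in I_\alpha .
\]
\end{lemm}

\begin{proof}
Let $G$ be generic for $\B_\alpha$. For $b\in G$ and $\alpha_0<\alpha$, put
\[
E(b,\alpha_0)=\{i\in I_\alpha\mid\ell(i)\ge\alpha_0\text{ and }\pi_i(b)\in G\}.
\]
This set is nonempty by genericity. Indeed, given $0\ne b'\le b$, choose $i$ with $\ell(i)\ge\alpha_0$ and $\pi_i(b')\ne0$. Then $b'\wedge\pi_i(b')$ is nonzero, since $\pi_i$ maps it to $\pi_i(b')$, and it forces $i\in E(b,\alpha_0)$. The sets $E(b,\alpha_0)$ are closed under finite intersections. So in $V[G]$ there is a (possibly principal) ultrafilter $D$ on $I_\alpha$ containing all of them. For a $\B_\alpha$-real $u$, declare
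\[
u^G\in\F^G\iff\{i\in I_\alpha\mid(\pi_iu)^G\in\F_{\ell(i)}^G\}\in D.
\]

This does not depend on the choice of the name. If $u^G=v^G$, then $b=\val{u=v}\in G$, and $b\le u(k)\leftrightarrow v(k)$ for every $k$. Hence $\pi_i(b)\le\val{\pi_iu=\pi_iv}$, and so $(\pi_iu)^G=(\pi_iv)^G$ for all $i\in E(b,0)$. Each map $u\mapsto\pi_iu$ preserves intersections and complements and fixes finite sets. Therefore $\F^G$ is a nonprincipal ultrafilter. Let $\F$ be a name for it.

Given $b$, $u$, and $\alpha_0$, take a generic $G$ containing $b$. There is $i\in E(b,\alpha_0)$ with $(\pi_iu)^G\in\F^G_{\ell(i)}$. For this $i$, the meet in the statement belongs to $G$, so it is nonzero.
\end{proof}

\section{Completing two lines to a grid}\label{sec:grid}

Fix axes $I$ and $J$ of lengths $\kappa$ and $\lambda$. In this section, $\kappa$ and $\lambda$ can be any nonzero ordinals. We write $s_i$ for the stems of $I$ and $t_j$ for those of $J$.

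\begin{defi}\label{def:grid}
A \emph{grid} is a family $\langle\B_{\xi,\beta}\mid\xi<\kappa,\ \beta<\lambda\rangle$ of complete Boolean algebras with commuting complete embeddings $\B_{\zeta,\gamma}\to\B_{\xi,\beta}$ for $\zeta\le\xi$ and $\gamma\le\beta$, which we treat as inclusions, such that:
\begin{enumerate}
\item[(G1)] Each \emph{column} $\langle\B_{\xi,\beta}\mid\xi<\kappa\rangle$ is a line over $I$, with retractions $\pi^\beta_i$, ultrafilters $\U_{\xi,\beta}$, and reals $r_\xi$ which do not depend on $\beta$. For $\gamma<\beta$, the map $\pi_i^\beta$ extends $\pi_i^\gamma$.
\item[(G2)] Each \emph{row} $\langle\B_{\xi,\beta}\mid\beta<\lambda\rangle$ is a line over $J$, with retractions $\rho^\xi_j$, ultrafilters $\W_{\xi,\beta}$, and reals $m_\beta$ which do not depend on $\xi$. For $\zeta<\xi$, the map $\rho_j^\xi$ extends $\rho_j^\zeta$.
\item[(G3)] If $\xi>0$ and $\beta$ is a limit, then the nonzero elements of the form
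\[
x\wedge y\quad(\xi\text{ a limit}),\qquad x\wedge y\wedge\val{r_{\xi-1}\subseteq u}\quad(\xi\text{ a successor})
\]
are dense in $\B_{\xi,\beta}$. Here $x\in\bigcup_{\gamma<\beta}\B_{\xi,\gamma}$, $y\in\bigcup_{\zeta<\xi}\B_{\zeta,\beta}$, and $u$ is a $\B_{\xi-1,\beta}$-real.
\end{enumerate}
\end{defi}

Since the retractions cohere, we drop their superscripts.

\begin{theo}\label{thm:grid}
Let a line over $I$ of length $\kappa$ and a line over $J$ of length $\lambda$ be given, with the same initial algebra. Then there is a grid which has the first as column $0$ and the second as row $0$.
\end{theo}

The proof takes the rest of this section. It is a recursion on the pairs $(\xi,\beta)$ in lexicographic order. Fix $\xi,\beta>0$, and suppose that the algebras and retractions have been constructed at all vertices $(\zeta,\gamma)\ne(\xi,\beta)$ with $\zeta\le\xi$ and $\gamma\le\beta$. The name $\U_{\zeta,\gamma}$ is chosen at the vertex $(\zeta+1,\gamma)$, and $\W_{\zeta,\gamma}$ at the vertex $(\zeta,\gamma+1)$. Put
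\[
X=\bigcup_{\gamma<\beta}\B_{\xi,\gamma},\qquad Y=\bigcup_{\zeta<\xi}\B_{\zeta,\beta},\qquad Z=\bigcup_{\zeta<\xi,\ \gamma<\beta}\B_{\zeta,\gamma}.
\]
From now on, $i$ ranges over $I_\xi$ and $j$ over $J_\beta$. The maps $\pi_i$ are already defined on $X$, and the maps $\rho_j$ on $Y$. The construction is symmetric in rows and columns, so each argument below has a mirror image.

\subsection{Definition of the forcing at a vertex}

If $\xi$ is a successor, let $r=r_{\xi-1}$. Obtain $\U_{\xi-1,\beta}$ by applying Lemma~\ref{lem:pull} to stage $\beta$ of row $\xi-1$ and the names $\U_{\xi-1,\gamma}$, $\gamma<\beta$. An \emph{$r$-promise} is a $\B_{\xi-1,\beta}$-real $u$ which is forced to be in $\U_{\xi-1,\beta}$. For such $u$, let
\[
K_j(u)=\val{\rho_ju\in\U_{\xi-1,\ell(j)}}.
\]
If $\xi$ is a limit, let $r=\emptyset$, let $\omega$ be the only $r$-promise, and let $K_j(\omega)=1$.

Symmetrically, if $\beta$ is a successor, let $m=m_{\beta-1}$. Obtain $\W_{\xi,\beta-1}$ by applying Lemma~\ref{lem:pull} to stage $\xi$ of column $\beta-1$ and the names $\W_{\zeta,\beta-1}$, $\zeta<\xi$. An \emph{$m$-promise} is a $\B_{\xi,\beta-1}$-real $v$ which is forced to be in $\W_{\xi,\beta-1}$, and
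\[
L_i(v)=\val{\pi_iv\in\W_{\ell(i),\beta-1}}.
\]
If $\beta$ is a limit, let $m=\emptyset$, let $\omega$ be the only $m$-promise, and let $L_i(\omega)=1$.

By Lemma~\ref{lem:pull} in the successor cases and by (L1) in the limit cases, we have for all promises $u$ and $v$:
\begin{align}
0\ne b\in\B_{\ell(i),\beta}&\implies\rho_j(b)\wedge K_j(u)\neq0\ \text{ for cofinally many }j,\label{eq:K}\\
0\ne b\in\B_{\xi,\ell(j)}&\implies\pi_i(b)\wedge L_i(v)\ne0\ \text{ for cofinally many }i.\label{eq:L}
\end{align}

A \emph{precondition} is a quadruple $p=(x,y,u,v)$ where $x\in X$, $y\in Y$, $u$ is an $r$-promise, and $v$ is an $m$-promise. Its intended meaning is that $x$ and $y$ hold, $r\subseteq u$, and $m\subseteq v$. Preconditions form a meet-semilattice under the coordinatewise operations.

We call $i$ \emph{admissible} for $p$ if $y\in\B_{\ell(i),\beta}$, and $j$ \emph{admissible} for $p$ if $x\in\B_{\xi,\ell(j)}$. All indices of sufficiently high level are admissible; in a successor direction, every index is. For admissible $i$ and $j$, define
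\begin{align*}
P_i(p)&=\pi_i(x)\wedge y\wedge\val{s_i\subseteq u}\wedge\val{m\subseteq\pi_iv}\ \in\ \B_{\ell(i),\beta},\\
Q_j(p)&=x\wedge\rho_j(y)\wedge\val{r\subseteq\rho_ju}\wedge\val{t_j\subseteq v}\ \in\ \B_{\xi,\ell(j)}.
\end{align*}
So $P_i(p)$ is what $p$ demands while $r$ pauses at $s_i$, and $Q_j(p)$ is what $p$ demands while $m$ pauses at $t_j$. Both are computed in algebras which have already been constructed. The preconditions for which a given $i$ is admissible are closed under meets, and $P_i$ preserves these meets. The same holds for $Q_j$.

\begin{lemm}\label{lem:switch}
For a precondition $p$, the following are equivalent:
\begin{enumerate}
\item $P_i(p)\ne0$ for some admissible $i$.
\item $Q_j(p)\ne0$ for cofinally many admissible $j$.
\item $Q_j(p)\ne0$ for some admissible $j$.
\item $P_i(p)\ne0$ for cofinally many admissible $i$.
\end{enumerate}
\end{lemm}

\begin{proof}
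Let $p=(x,y,u,v)$, and let $i$ and $j$ be admissible. Then $\pi_i(x)$ and $\rho_j(y)$ lie in $\B_{\ell(i),\ell(j)}$, which is fixed pointwise by both $\pi_i$ and $\rho_j$. Put
\[
c=\pi_i(x)\wedge\rho_j(y)\wedge\val{s_i\subseteq\rho_ju}\wedge\val{t_j\subseteq\pi_iv}.
\]
We have $\rho_j\val{m\subseteq\pi_iv}=\val{t_j\subseteq\pi_iv}\wedge L_i(v)$. For successor $\beta$ this is (L2) in row $\ell(i)$, and for limit $\beta$ both sides are $1$. Consequently $\rho_j(P_i(p))=c\wedge L_i(v)$. In the same way, (L2) in column $\ell(j)$ gives $\pi_i(Q_j(p))=c\wedge K_j(u)$. Hence
\begin{equation}\label{eq:switch}
\rho_j(P_i(p))\wedge K_j(u)=\pi_i(Q_j(p))\wedge L_i(v).
\end{equation}

If $P_i(p)\ne0$, then by \eqref{eq:K} the left side of \eqref{eq:switch} is nonzero for cofinally many admissible $j$. For these $j$ we have $Q_j(p)\ne0$. So (1) implies (2). Likewise, (3) implies (4) by \eqref{eq:L}. The remaining two implications are trivial.
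\end{proof}

A \emph{condition} is a precondition which satisfies the statements of Lemma~\ref{lem:switch}. We define $\B_{\xi,\beta}$ to be the Boolean completion of the poset of conditions.

Let $e$ be the canonical map from conditions to $\B_{\xi,\beta}$, and set $e(p)=0$ if $p$ is not a condition. By item (4), any precondition above a condition is a condition. So two conditions $p,q$ are compatible if and only if $p\wedge q$ is a condition, and then $p\wedge q$ is their greatest lower bound. It follows that $e(p\wedge q)=e(p)\wedge e(q)$ for all preconditions.

\subsection{Complete embeddings}

\begin{lemm}\label{lem:emb}
The map $y\mapsto e(1,y,\omega,\omega)$ is a complete embedding on each $\B_{\zeta,\beta}$ with $\zeta<\xi$. The map $x\mapsto e(x,1,\omega,\omega)$ is a complete embedding on each $\B_{\xi,\gamma}$ with $\gamma<\beta$. The two maps agree on $Z$.
\end{lemm}

\begin{proof}
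The first map preserves meets. Since $P_i(1,y,\omega,\omega)=y$ for admissible $i$, it sends $y$ to $0$ if and only if $y=0$. It remains to see that it preserves maximal antichains. Let $\mathcal A$ be a maximal antichain of $\B_{\zeta,\beta}$, and let $p$ be a condition. Choose an admissible $i$ with $\ell(i)\ge\zeta$ and $P_i(p)\neq0$. As $\mathcal A$ is maximal in $\B_{\ell(i),\beta}$, there is $a\in\mathcal A$ with
\[
P_i\bigl(p\wedge(1,a,\omega,\omega)\bigr)=P_i(p)\wedge a\ne0 .
\]
So $p$ is compatible with $(1,a,\omega,\omega)$. The second map is treated symmetrically.

Let $z\in Z$. For all $i$ of sufficiently high level, $P_i(z,\neg z,\omega,\omega)=z\wedge\neg z=0$. So $(z,\neg z,\omega,\omega)$ is not a condition, which means $e(z,1,\omega,\omega)\le e(1,z,\omega,\omega)$. Applying this to $\neg z$ gives equality.
\end{proof}

The new embeddings therefore commute with the old ones, and we regard $X$ and $Y$ as subalgebras of $\B_{\xi,\beta}$. Next we check that preconditions have their intended meaning.

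\begin{lemm}\label{lem:meaning}
$e(x,y,u,v)=x\wedge y\wedge\val{r\subseteq u}\wedge\val{m\subseteq v}$ for every precondition $(x,y,u,v)$.
\end{lemm}

\begin{proof}
By symmetry, and since $e$ preserves meets, it suffices to show that $e(1,1,u,\omega)=\val{r\subseteq u}$. This is trivial for limit $\xi$, so let $\xi$ be a successor. For $k<\omega$, let $q_k=(r(k),\neg u(k),\omega,\omega)$. Then $\val{r\not\subseteq u}=\bigvee_ke(q_k)$. By Lemma~\ref{lem:basic}(1), $P_i(q_k)$ equals $\neg u(k)$ if $k\in s_i$, and $0$ otherwise. Also $P_i(1,1,u,\omega)=\val{s_i\subseteq u}$.

It follows that $P_i(q_k)\wedge P_i(1,1,u,\omega)=0$ for all $i$ and $k$. Hence $e(1,1,u,\omega)$ is disjoint from every $e(q_k)$. It also follows that, for every $i$,
\[
P_i(1,1,u,\omega)\vee\bigvee_{k\in s_i}P_i(q_k)=1 .
\]
Given a condition $p$, apply this to an $i$ with $P_i(p)\ne0$. We see that $p$ is compatible with $(1,1,u,\omega)$ or with some $q_k$. Thus $e(1,1,u,\omega)$ is the complement of $\bigvee_ke(q_k)$.
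\end{proof}

In particular, (G3) holds at $(\xi,\beta)$.

\subsection{Extending the retractions}

\begin{lemm}\label{lem:extend}
Each $\pi_i$ extends from $X$ to a retraction $\B_{\xi,\beta}\to\B_{\ell(i),\beta}$ in such a way that $\langle\B_{\zeta,\beta}\mid\zeta\le\xi\rangle$ is a line. Each $\rho_j$ extends from $Y$ to a retraction $\B_{\xi,\beta}\to\B_{\xi,\ell(j)}$ in such a way that $\langle\B_{\xi,\gamma}\mid\gamma\le\beta\rangle$ is a line.
\end{lemm}

\begin{proof}
We prove the first statement. Fix $i$, and let $S$ be the set of preconditions for which $i$ is admissible. Apply Lemma~\ref{lem:hom} to $P_i$ and $e$. We obtain a homomorphism $\pi_i'\colon\B_{\xi,\beta}\to\B_{\ell(i),\beta}$ with
\begin{equation}\label{eq:lower}
\pi'_i(e(p))\ge P_i(p)\qquad\text{for all }p\in S.
\end{equation}
Taking $p=(1,y,\omega,\omega)$ gives $\pi'_i(y)\ge y$ for all $y\in\B_{\ell(i),\beta}$, so $\pi'_i$ is a retraction. Taking $p=(x,1,\omega,\omega)$ gives $\pi_i'(x)\ge\pi_i(x)$ for all $x\in X$, so $\pi'_i$ extends $\pi_i$.

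Every nonzero element of $\B_{\xi,\beta}$ is above $e(p)$ for some condition $p$. So (L1) follows from \eqref{eq:lower} and Lemma~\ref{lem:switch}(4).

If $\xi$ is a successor, we verify (L2) by Lemma~\ref{lem:crit}. The values $\val{s_i\subseteq r}$ and $\val{r\subseteq s_i}$ lie in $\B_{\xi,0}$, where $\pi'_i$ agrees with $\pi_i$. Hence (a) holds because column $0$ is a line. If $u$ is an $r$-promise, then Lemma~\ref{lem:meaning} and \eqref{eq:lower} give
\[
\pi'_i\val{r\subseteq u}\ge P_i(1,1,u,\omega)=\val{s_i\subseteq u},
\]
which is (b).
\end{proof}

This completes the recursion, and with it the proof of Theorem~\ref{thm:grid}.

\section{Chain conditions and the final model}\label{sec:cc}

We now prove Main Theorem~\ref{main}. Let $V$ be the extension of $V_0$ by $\mu$ Cohen reals. In $V$ we have $\cc=\mu=\mu^{<\kappa}$, the cardinals $\kappa<\lambda$ are regular, and the regular cardinals below $\kappa$ form a stationary subset of $\kappa$. We work in $V$.

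Apply Lemma~\ref{lem:mathias} twice. The first line has length $\kappa$, and $C_\xi$ is the poset $(\xi+1)^{<\omega}$ which makes $\xi$ countable. The second line has length $\lambda$, and its posets $C_\beta$ are trivial, so its algebras are c.c.c. The two axes satisfy
\begin{equation}\label{eq:sizes}
|I_\xi|\le|\xi|+\aleph_0\qquad\text{and}\qquad|J_\beta|\le\cf(\beta)+\aleph_0 .
\end{equation}
By Theorem~\ref{thm:grid}, there is a grid with the first line as column $0$ and the second as row $0$. Let
\[
\C_\beta=\bigcup_{\xi<\kappa}\B_{\xi,\beta}\qquad\text{and}\qquad\B=\bigcup_{\beta<\lambda}\C_\beta .
\]
We will force with the nonzero elements of $\B$. Every maximal antichain of an algebra $\B_{\xi,\beta}$ is maximal in $\B$.

\subsection{The rows}

\begin{lemm}\label{lem:rows}
Let $\xi<\kappa$ and $\beta<\lambda$.
\begin{enumerate}
\item Every antichain of $\B_{\xi,\beta}$ has size at most $|\xi|+\aleph_0$.
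\item If $\beta$ is a limit and $\cf(\beta)>|\zeta|+\aleph_0$ for all $\zeta<\xi$, then $\bigcup_{\gamma<\beta}\B_{\xi,\gamma}$ is dense in $\B_{\xi,\beta}$.
\item If $\cf(\beta)>|\xi|+\aleph_0$, then $\bigcup_{\gamma<\beta}\B_{\xi,\gamma}=\B_{\xi,\beta}$.
\end{enumerate}
\end{lemm}

\begin{proof}
(1) By \eqref{eq:sizes}, there are at most $|\xi|+\aleph_0$ descents from $\xi$ to $0$ in column $\beta$. Each is a homomorphism into the c.c.c.\ algebra $\B_{0,\beta}$, so it is nonzero on only countably many members of a given antichain. By Lemma~\ref{lem:basic}(3), every member has a nonzero image under some descent.

We prove (2) and (3) together by induction on $\xi$. For $\xi=0$, item (2) holds because row $0$ is a finite support iteration. For $\xi>0$, consider an element of the dense set in (G3). The element $y$ and, in the successor case, the countably many values of $u$ lie in a row $\zeta<\xi$. By (3) for $\zeta$, and since $\cf(\beta)$ is uncountable, they all lie in $\B_{\zeta,\gamma}$ for some $\gamma<\beta$. We may assume that $x\in\B_{\xi,\gamma}$ as well. Then the given element belongs to $\B_{\xi,\gamma}$. This proves (2).

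Under the hypothesis of (3), items (1) and (2) show that every $b\in\B_{\xi,\beta}$ is the supremum of fewer than $\cf(\beta)$ elements of $\bigcup_{\gamma<\beta}\B_{\xi,\gamma}$. These lie in a single complete subalgebra $\B_{\xi,\gamma}$, and hence so does $b$.
\end{proof}

\subsection{The columns}
By (G2), each $\rho_j$ with $j\in J_\beta$ is a homomorphism $\C_\beta\to\C_{\ell(j)}$ which is the identity on $\C_{\ell(j)}$. Consequently, a descent from $\beta$ to $\gamma$ over $J$ acts on the whole of $\C_\beta$ and is the identity on $\C_\gamma$.

\begin{lemm}\label{lem:cc}
Every $\C_\beta$ has the $\kappa$-c.c., and so does $\B$.
\end{lemm}

\begin{proof}
As $\lambda>\kappa$ is regular, any $\kappa$ elements of $\B$ lie in a single $\C_\beta$. So it suffices to prove the first assertion, which we do by induction on $\beta$.

Column $0$ is a finite support iteration each of whose iterands is a union of fewer than $\kappa$ centered sets. As $\kappa$ is regular and uncountable, $\C_0$ has the $\kappa$-c.c.

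Suppose that $\beta$ is a successor, or a limit with $\cf(\beta)<\kappa$. Then $|J_\beta|<\kappa$. Given $\kappa$ nonzero elements of $\C_\beta$, by (L1) there is one $j\in J_\beta$ such that $\rho_j$ is nonzero on $\kappa$ of them. Two of the images are compatible in $\C_{\ell(j)}$, so the corresponding elements are compatible.

If $\cf(\beta)\ge\kappa$, then $\C_\beta=\bigcup_{\gamma<\beta}\C_\gamma$ by Lemma~\ref{lem:rows}(3). This settles the case $\cf(\beta)>\kappa$.

Finally, suppose that $\cf(\beta)=\kappa$. Let $\langle\beta_\delta\mid\delta<\kappa\rangle$ be strictly increasing, continuous, and cofinal in $\beta$, and let $\langle p_\delta\mid\delta<\kappa\rangle$ be nonzero elements of $\C_\beta$. Each of them lies in an earlier column. So there is a club $E\subseteq\kappa$ such that $p_\varepsilon\in\B_{\delta,\beta_\delta}$ whenever $\varepsilon<\delta\in E$.

Let $\delta\in E$ be a regular uncountable cardinal. Then $\cf(\beta_\delta)=\delta$, so Lemma~\ref{lem:rows}(2) applies at the vertex $(\delta,\beta_\delta)$. Hence there are $\eta(\delta)<\delta$ and a nonzero $q_\delta\in\B_{\delta,\beta_{\eta(\delta)}}$ below the projection of $p_\delta$ to $\B_{\delta,\beta_\delta}$. Thus
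\begin{equation}\label{eq:red}
\text{every nonzero }b\in\B_{\delta,\beta_\delta}\text{ with }b\le q_\delta\text{ is compatible with }p_\delta .
\end{equation}
The set of these $\delta$ is stationary. By Fodor's lemma, it has a stationary subset $T$ on which $\eta$ is constant. So there is $\gamma<\beta$ with $q_\delta\in\C_\gamma$ for all $\delta\in T$.

For $\delta\in T$ we have $p_\delta\wedge q_\delta\neq0$. By Lemma~\ref{lem:basic}(3), choose a descent $\sigma_\delta$ from $\beta$ to $\gamma$ such that
\[
b_\delta=\sigma_\delta(p_\delta\wedge q_\delta)=\sigma_\delta(p_\delta)\wedge q_\delta\ne0 .
\]
Since $\C_\gamma$ has the $\kappa$-c.c., there are $\varepsilon<\delta$ in $T$ with $b_\varepsilon\wedge b_\delta\ne0$. Then
\[
\sigma_\varepsilon(p_\varepsilon\wedge q_\delta)=\sigma_\varepsilon(p_\varepsilon)\wedge q_\delta\ge b_\varepsilon\wedge b_\delta\neq0 .
\]
So $p_\varepsilon\wedge q_\delta$ is a nonzero element of $\B_{\delta,\beta_\delta}$ below $q_\delta$. By \eqref{eq:red}, $p_\varepsilon$ and $p_\delta$ are compatible.
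\end{proof}

\subsection{The two towers generate ultrafilters}

\begin{proof}[Proof of Main Theorem~\ref{main}]
Let $G$ be generic for $\B$ over $V$. By Lemma~\ref{lem:cc}, $V[G]$ is a $\kappa$-c.c.\ extension of $V_0$. So cardinals and cofinalities $\ge\kappa$ are preserved. Column $0$ makes every ordinal below $\kappa$ countable, and therefore $\kappa=\omega_1$ in $V[G]$.

By Lemma~\ref{lem:mathias}(2), the sequences $\langle r_\xi^G\mid\xi<\kappa\rangle$ and $\langle m_\beta^G\mid\beta<\lambda\rangle$ are $\subseteq^*$-decreasing. Let $x\subseteq\omega$ be in $V[G]$. By the $\kappa$-c.c., a nice name for $x$ involves fewer than $\kappa$ elements of $\B$. Hence $x\in V[G\cap\B_{\xi,\beta}]$ for some $\xi<\kappa$ and $\beta<\lambda$. Both $\U^G_{\xi,\beta}$ and $\W^G_{\xi,\beta}$ are ultrafilters of this intermediate model. By Lemma~\ref{lem:basic}(2) for column $\beta$, the infinite set $r^G_\xi$ is almost contained in $x$ or in $\omega\setminus x$. By the same lemma for row $\xi$, so is $m^G_\beta$. Thus the first sequence generates a simple $P_{\omega_1}$-point, and the second generates a simple $P_\lambda$-point.

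In particular $\uu=\omega_1$, and so $\hh=\bb=\rr=\omega_1$. Lemma~\ref{lem:two} gives $\sss=\dd=\lambda$.

It remains to compute $\cc$. In $V$, we have $|\B_{\xi,\beta}|\le\mu$ by induction on the vertices. Indeed, $\B_{\xi,\beta}$ has a dense subset of size at most $\mu^{\aleph_0}=\mu$, its antichains have size less than $\kappa$, and $\mu^{<\kappa}=\mu$. So $|\B|\le\mu$, and there are at most $\mu$ nice names for reals. Since $V$ already contains $\mu$ reals, $\cc=\mu$ in $V[G]$.
\end{proof}

\section{Further discussion and questions}\label{sec:disc}

\subsection{Branches which generate ultrafilters}
A \emph{cofinal branch} through a distributivity matrix $\langle A_\xi\mid\xi<\theta\rangle$ is a $\subseteq^*$-decreasing sequence $\langle a_\xi\mid\xi<\theta\rangle$ with $a_\xi\in A_\xi$. In the language of~\cite{FKW}, our result takes the following form.

\begin{coro}
In the model of Main Theorem~\ref{main}, let $\theta$ be regular and uncountable. There is a distributivity matrix of height $\theta$ with a cofinal branch which generates an ultrafilter if and only if $\theta\in\{\omega_1,\lambda\}$.
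\end{coro}

\begin{proof}
If there is such a branch and $\theta>\omega_1$, then $\theta=\dd=\lambda$ by Lemma~\ref{lem:two}.

Conversely, let $\theta\in\{\omega_1,\lambda\}$, and let $\langle a_\xi\mid\xi<\theta\rangle$ generate an ultrafilter, with $a_0$ coinfinite. There is a distributivity matrix $\langle A'_\xi\mid\xi<\theta\rangle$ on the set $\omega\setminus a_0$. For $\theta=\omega_1=\hh$ this is classical~\cite{BPS}. For $\theta=\lambda=\sss$ it follows from Brendle's theorem~\cite{BrBase} that every regular cardinal in $[\sss,\cc]$ is the height of such a matrix.

For $0<\eta<\theta$, let $M_\eta$ be maximal among the almost disjoint families of infinite sets which are almost disjoint from $a_\eta$ and almost contained in every $a_\zeta$ with $\zeta<\eta$. Put
\[
A_\xi=A'_\xi\cup\{a_\xi\}\cup\bigcup_{0<\eta\le\xi}M_\eta .
\]
These are almost disjoint families which refine one another. They are maximal: if $b\subseteq a_0$ and $\eta\le\xi$ is least with $b\not\subseteq^*a_\eta$, then $b\setminus a_\eta$ has infinite intersection with a member of $M_\eta$. They have no common refinement, because the $A'_\xi$ have none.
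\end{proof}

\subsection{Near coherence}
Two ultrafilters are \emph{nearly coherent} if they have the same image under some finite-to-one map. Blass and Mildenberger~\cite{BlMi} proved that $\rr<\sss$ implies that there are at most two near-coherence classes. By Lemma~\ref{lem:two}(1), our two simple $P$-points are not nearly coherent. So the following statement, which holds with $\cc=\omega_2$ in the model of~\cite{BM}, is compatible with arbitrarily large $\dd$.

\begin{coro}
In the model of Main Theorem~\ref{main}, there are exactly two near-coherence classes of ultrafilters.
\end{coro}

\subsection{Questions}
Theorem~\ref{thm:grid} needs no large cardinal and applies to lines of any lengths. It does not assert that the grid is c.c.c.\ when the two given lines are. Lemma~\ref{lem:cc} relies instead on the vertices $(\delta,\beta_\delta)$ with $\delta$ regular, at which the earlier columns are dense. This is the source of both restrictions in the Main Theorem.

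\begin{ques}
Can the consistency of $\uu=\omega_1$ and $\sss>\omega_2$ be proved from the consistency of ZFC alone?
\end{ques}

\begin{ques}
Is it consistent that there are a simple $P_\theta$-point and a simple $P_\lambda$-point with $\omega_1<\theta<\lambda$?
\end{ques}

\end{document}
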